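\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\newtheorem*{remark}{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}

\title{Construction of rank $n$ vector bundles on $n$-folds\\
with prescribed class in $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

It is an old problem to decide which topological vector bundles on a
complex projective variety, and above all on $\PP^n$, are algebraic.
Accounts can be found in \cite[Chapter I, \S6]{OSS} and \cite{ABH}.
Schwarzenberger \cite{Sch} solved the problem for surfaces. On $\PP^3$
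every topological bundle is algebraic, by the work of Horrocks
\cite{Hor68} and Atiyah and Rees \cite{AR} in rank two and of Vogelaar
\cite{Vog} in rank three. B\u{a}nic\u{a} and Putinar \cite{BP} treated
smooth projective threefolds. Much less is known from dimension four on;
see the introduction of \cite{AFH}.

The topology is simplest in the stable range, where the rank is at least
the dimension. There a topological bundle is determined by its class in
$K$-theory. On $\PP^n$ the bundles of rank $n$ are classified by their
Chern classes, which are subject only to Schwarzenberger's congruences
\cite{Tho}. So the question is whether an algebraic $K$-theory class of
rank at least the dimension is the class of a vector bundle. On an affine
variety this follows from Serre's splitting theorem \cite{Ser}. On a
projective variety the same argument lowers the rank only by dividing out
very negative line bundles, and this changes the class. Moreover, by
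Bogomolov's inequality, many classes contain no semistable bundle. I know
of no published solution even for $\PP^n$ with $n\geq 4$.

We settle the question in every dimension. Write $K(X)$ for the
Grothendieck group of algebraic vector bundles on $X$.

\begin{theorem}\label{main}
Let $X$ be a connected quasi-projective scheme of dimension $n\geq 1$
over an infinite field. Then every $\xi\in K(X)$ of rank at least $n$ is
the class of a vector bundle. If $X$ is projective and $n\geq 2$, the
vector bundles of class $\xi$ form an unbounded family.
\end{theorem}

In particular, {\em for every $n$, every topological complex vector bundle
of rank at least $n$ on $\PP^n(\C)$ is algebraic}. The corresponding
statement holds on all flag varieties and all smooth projective toric
varieties (see Section~\ref{complex}). The essential case of the theorem
is rank exactly $n$, and the statement is false in every smaller rank. We
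prove nothing about the algebraizability of topological bundles of rank
less than $n$.

The proof rests on a sequence of bundles $W_m$ of rank $n-1$. They are
variants of the bundles constructed by Boralevi, Faenzi and Lella
\cite{BFL}, which generalise Tango's bundle \cite{Tan} and are presented
by matrices of constant rank of the kind found by Westwick \cite{Wes}. We
give the variables unequal degrees, a device due to Horrocks \cite{Hor78}
and applied to Tango's bundle by Cascini \cite{Cas}. For a suitable choice
of degrees, nearly all terms of the resolution of $W_m$ cancel in
$K$-theory. This leaves room for $m$ elementary modifications, and we
reach the desired class by omitting some of them and performing others
twice.

\section{General remarks}\label{general}

We first fix the notation. Throughout, $k$ is an infinite field, and $X$
and $n$ are as in Theorem~\ref{main}. Let $\cO(1)$ be a very ample line
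bundle on $X$. As $k$ is infinite, it has sections $x_0,\dots,x_n$ without
common zero. Put
\[
y=[\cO(-1)],\qquad v=y-1 .
\]
The Koszul complex of $x_0,\dots,x_n$ shows that $v^{n+1}=0$. Hence $K(X)$
is an algebra over the ring
\[
\Lambda=\Z[v]/(v^{n+1}),
\]
in which $y=1+v$ is a unit. An element of $\Lambda$ and its image in
$K(X)$ will be denoted by the same letter.

For $\beta=\sum_{j=1}^n b_jv^j$ in the ideal $v\Lambda$ of $\Lambda$,
define
\[
\|\beta\|=\max_{1\leq j\leq n}|b_j|^{1/j}.
\]
For an integer $s\geq 0$ and $j\geq1$, the coefficient of $v^j$ in
$y^{-s}$ has absolute value $\binom{s+j-1}{j}\leq s^j$. By the binomial
theorem we get
\begin{equation}\label{norm}
\|\beta+\beta'\|\leq\|\beta\|+\|\beta'\|,\qquad
\|y^{-s}-1\|\leq s,\qquad
\|y^{-s}\beta\|\leq\|\beta\|+s .
\end{equation}

Let $\cS\subset K(X)$ be the set of classes $[G]-\rank G$, where $G$ runs
over the globally generated vector bundles. It contains $0$ and is closed
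under addition. The next lemma is Serre's well known general position
argument.

\begin{lemma}\label{serre}
A globally generated bundle of rank greater than $n$ has a nowhere
vanishing section. Consequently, if $\gamma\in\cS$, then $n+\gamma$ is the
class of a globally generated bundle of rank $n$.
\end{lemma}

\begin{proof}
Let $V$ be a finite dimensional space of sections generating a bundle $G$
of rank greater than $n$. The pairs $(x,s)\in X\times V$ with $s(x)=0$
form a vector bundle over $X$, whose total space has dimension
$n+\dim V-\rank G<\dim V$. Its image in $V$ is not dense. Since $k$ is
infinite, some $k$-point of $V$ lies outside the image.

The quotient of $G$ by such a section is again a globally generated
bundle. The second assertion follows by repeating this step, or by adding
a trivial bundle if the rank is less than $n$.
\end{proof}

\begin{lemma}\label{modify}
Let $\gamma\in\cS$ and let $Q$ be a polynomial with non-negative integer
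coefficients. Then
\[
n+\gamma+(1-y)Q(y)
\]
is the class of a vector bundle of rank $n$.
\end{lemma}

\begin{proof}
Write $Q(y)=y^{a_1}+\dots+y^{a_l}$ with $0\leq a_1\leq\dots\leq a_l$. Let
$G_0$ be a globally generated bundle of class $n+\gamma$. Suppose we have
a bundle $G_{i-1}$ of rank $n$ such that $G_{i-1}(a_i+1)$ is globally
generated. Lemma~\ref{serre}, applied to $G_{i-1}(a_i+1)\oplus\cO(1)$,
gives an exact sequence of vector bundles
\begin{equation}\label{step}
0\to\cO(-a_i-1)\to G_{i-1}\oplus\cO(-a_i)\to G_i\to 0 .
\end{equation}
Here $[G_i]=[G_{i-1}]+(1-y)y^{a_i}$. The bundle $G_i(a_i+1)$ is globally
generated, and so are its positive twists. Thus we may continue, and $G_l$
has the required class.
\end{proof}

\begin{remark}
Twisting by a line bundle does not affect whether a class is the class of
a vector bundle. So it suffices to write some twist of $\xi$ in the form
given in Lemma~\ref{modify}. The whole difficulty is the condition that
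$Q$ have no negative coefficient.
\end{remark}

\section{The Construction}\label{construction}

Let $m\geq 1$ be an integer. Choose $q\in k^*$ such that $q^i\neq 1$ for
$1\leq i\leq mn$. Let $T$ be an indeterminate, and put
\[
f_i=x_i^{\,i+1}\in H^0(\cO(i+1)),\qquad f(T)=\sum_{i=0}^n f_iT^i .
\]
Consider the bundles
\[
F_1=\bigoplus_{j=0}^{mn}\cO(j)\,T^j,\qquad
F_0=\bigoplus_{l=1}^{mn+n-1}\cO(l+1)\,T^l ,
\]
whose local sections we regard as polynomials in $T$. Define
\[
g(T)=f(T)f(qT)\cdots f(q^{m-1}T).
\]
The coefficient of $T^j$ in $g$ is a section of $\cO(m+j)$, so $g$ is a
map $\cO(-m)\to F_1$. For a local section $h$ of $F_1$, define
\[
D(h)=f(T)\,h(qT)-f(q^mT)\,h(T).
\]
Finally let
\[
\sigma=y^{-1}+\dots+y^{-n}=[\cO(1)\oplus\dots\oplus\cO(n)] .
\]

\begin{claim}\label{c1}
$D$ maps $F_1$ to $F_0$. Its cokernel $W_m$ is a globally generated vector
bundle of rank $n-1$, and the sequence
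\[
0\to\cO(-m)\xrightarrow{\ g\ }F_1\xrightarrow{\ D\ }F_0\to W_m\to 0
\]
is exact.
\end{claim}

\begin{claim}\label{c2}
There is a class $\gamma_m\in\cS$ such that
\[
\sigma y^{-mn}=n+\gamma_m+(1-y)(1+y+\dots+y^{m-1}).
\]
\end{claim}

\begin{remark}
Take the $f_i$ to be the coordinates of complex $\PP^n$, and replace $D$
by $h\mapsto fh'-mf'h$. The cokernel is then, up to twist, the dual of the
bundle $\mathcal{W}_{m+1,n}$ of \cite[Theorem 2]{BFL}. We use a difference
operator so that the construction works in all characteristics.
\end{remark}

The polynomial in Claim~\ref{c2} has $m$ consecutive coefficients equal to
$1$. Each of them can be changed by $\pm1$ without becoming negative. Call
a polynomial {\em ternary} if all its coefficients lie in $\{-1,0,1\}$.
The next claim says which elements of $v\Lambda$ such changes produce, and
the last one says that these are enough.

\begin{claim}\label{c3}
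There is a positive integer $C$, depending only on $n$, with the following
property. If $L$ is a positive integer and $\beta\in v\Lambda$ satisfies
$\|\beta\|\leq L$, then $\beta=(1-y)P(y)$ in $\Lambda$ for some ternary
polynomial $P$ of degree less than $CL$.
\end{claim}

\begin{claim}\label{c4}
Let $\eta\in K(X)$ have rank zero and let $\epsilon>0$. Then there are
arbitrarily large integers $m$ for which
\[
\eta y^{-mn}=\gamma+\beta\quad\text{with}\quad
\gamma\in\cS,\quad\beta\in v\Lambda,\quad\|\beta\|\leq\epsilon m .
\]
\end{claim}

The four claims are proved in Section~\ref{proofs}. Granting them, we
prove the first assertion of Theorem~\ref{main}.

If $\xi$ has rank $r>n$, we may realise $\xi-(r-n)$ and add a trivial
bundle. So assume that $\xi$ has rank $n$. Apply Claim~\ref{c4} with
$\eta=\xi-\sigma$ and $\epsilon=1/(2C)$, and take $m\geq 2C+2$. For
$L=\lceil\epsilon m\rceil$ we have
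\[
CL\leq m/2+C\leq m-1 .
\]
By Claim~\ref{c3}, $\beta=(1-y)P(y)$ with $P$ ternary of degree less than
$m-1$. Hence
\[
Q(y)=1+y+\dots+y^{m-1}+P(y)
\]
is a monic polynomial of degree $m-1$ with coefficients in $\{0,1,2\}$.
Adding the identities of Claims \ref{c2} and \ref{c4}, we obtain
\[
\xi y^{-mn}=n+(\gamma_m+\gamma)+(1-y)Q(y).
\]
By Lemma~\ref{modify} this is the class of a vector bundle $E'_m$. Then
$E_m=E'_m(-mn)$ is a vector bundle of class $\xi$.

\subsection{Unboundedness}

Suppose that $X$ is projective and $n\geq 2$. Choose a coherent sheaf $N$
with $H^n(X,N)\neq 0$, for example the dualising sheaf. Replacing $\cO(1)$
by a power at the outset, we may assume that $H^n(X,N(1))=0$.

Since $Q$ is monic of degree $m-1$, the exponents in the proof of
Lemma~\ref{modify} satisfy $a_l=m-1$ and $a_{l-1}\leq m-2$. So the last of
the sequences \eqref{step}, twisted by $\cO(m)$, has the form
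\[
0\to\cO\to G(1)\to E_m(mn+m)\to 0,
\]
where $G=G_{l-1}(m-1)\oplus\cO$ is globally generated. The sheaf
$G(1)\otimes N$ is a quotient of a direct sum of copies of $N(1)$, so its
$n$-th cohomology vanishes. It follows that
\[
H^{n-1}\bigl(X,E_m(mn+m)\otimes N\bigr)\to H^n(X,N)
\]
is surjective, and its source is non-zero. This holds for arbitrarily
large $m$, and $n-1>0$. Serre's vanishing theorem holds uniformly in a
bounded family, so the $E_m$ do not form a bounded family. The same is
true after adding a trivial summand. This proves the second assertion of
Theorem~\ref{main}.

\section{Proofs of the claims}\label{proofs}

\begin{enumerate}

\item For $h=\sum h_jT^j$ we have
\begin{equation}\label{matrix}
D(h)=\sum_{i=0}^n\sum_{j=0}^{mn}(q^j-q^{mi})f_ih_j\,T^{i+j}.
\end{equation}
The product $f_ih_j$ is a local section of $\cO(i+j+1)$. By the choice of
$q$, the scalar $q^j-q^{mi}$ vanishes exactly when $j=mi$. In particular
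it vanishes for $(i,j)=(0,0)$ and for $(i,j)=(n,mn)$. So $T^0$ and
$T^{mn+n}$ do not occur in $D(h)$, and $D$ maps $F_1$ to $F_0$. Also
$D(g)=0$, because both $f(T)g(qT)$ and $f(q^mT)g(T)$ equal
$\prod_{s=0}^m f(q^sT)$.

Now fix a point of $X$ with residue field $\kappa$, and trivialise
$\cO(1)$ there. Then $f$ becomes a non-zero element of $\kappa[T]$, and
hence so does $g$. Let $T^i$ be the lowest power of $T$ occurring in $f$.
Let $h\neq 0$ be in the kernel of $D$ on the fibre, and let $T^j$ be the
lowest power occurring in $h$. By \eqref{matrix}, the coefficient of
$T^{i+j}$ in $D(h)$ is $(q^j-q^{mi})f_ih_j$. Therefore $j=mi$. Thus all
non-zero elements of the kernel have the same order at $T=0$. This forces
the kernel to have dimension at most one, so it is spanned by $g$.

We have shown that $g$ vanishes nowhere, so that $F_1/\cO(-m)$ is a vector
bundle of rank $mn$, and that the induced map $F_1/\cO(-m)\to F_0$ is
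injective on every fibre. That map is therefore the inclusion of a
subbundle. Its cokernel $W_m$ is a vector bundle of rank
$(mn+n-1)-mn=n-1$. It is globally generated because $F_0$ is.

\item By Claim~\ref{c1},
\[
[W_m]=\sum_{a=2}^{mn+n}y^{-a}-\sum_{a=0}^{mn}y^{-a}+y^m
=\sigma y^{-mn}-1-y^{-1}+y^m .
\]
The bundle $W_m\oplus\cO(1)$ is globally generated of rank $n$. Hence
\[
\gamma_m=[W_m\oplus\cO(1)]-n=\sigma y^{-mn}-n-(1-y^m)
\]
lies in $\cS$, which is the claim.

\item We work in $\Z[y]=\Z[v]$, and give the zero polynomial degree
$-\infty$. The argument is a variant of Prouhet's construction \cite{Pro}
of equal sums of like powers. Define $e_0=1$ and $e_j=8e_{j-1}^2+1$. We
first prove the following, by induction on $j$.

\begin{quote}
$(*)$ If $L\geq1$ and $a$ are integers with $|a|\leq L^{j+1}$, there is a
ternary polynomial $R(y)$ of degree less than $e_jL$ such that
$R\equiv av^j \pmod{v^{j+1}}$.
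\end{quote}

For $j=0$ take $R=\pm\sum_{0\leq i<|a|}y^i$. Let $j\geq 1$, and put
\[
e=e_{j-1},\qquad L'=2eL,\qquad d=eL'=2e^2L .
\]
Choose $a''\equiv a\pmod d$ with $|a''|\leq d/2$, and put
$a'=(a-a'')/d-a''$. Then $a=a'd+a''(d+1)$, and both $|a'|$ and $|a''|$ are
at most
\[
\frac{|a|}{d}+\frac12+\frac d2\ \leq\ L^j+e^2L\ \leq\ (L')^j .
\]
The last inequality is clear for $j\geq 2$, and it holds for $j=1$ because
then $e=1$. By induction there are ternary polynomials $R'$ and $R''$ of
degree less than $eL'=d$, congruent to $a'v^{j-1}$ and $a''v^{j-1}$
modulo $v^j$. Put
\[
R=(y^d-1)R'+y^{2d}(y^{d+1}-1)R'' .
\]
The polynomials $R'$, $y^dR'$, $y^{2d}R''$ and $y^{3d+1}R''$ involve
pairwise disjoint sets of monomials, so $R$ is ternary. Its degree is at
most $4d<e_jL$. Since $y^s-1\equiv sv\pmod{v^2}$, we get
\[
R\equiv\bigl(a'd+a''(d+1)\bigr)v^j=av^j\pmod{v^{j+1}} .
\]
This proves $(*)$.

Now write $\beta=(1-y)\alpha$, where $\alpha=\sum_{j=0}^{n-1}\alpha_jv^j$
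and $|\alpha_j|\leq L^{j+1}$. Define $B_0=1$ and $B_{j+1}=(1+2e_j)B_j$.
For $0\leq j\leq n$ we construct a ternary polynomial $P_j$ of degree less
than $B_jL$ with $P_j\equiv\alpha\pmod{v^j}$. Start with $P_0=0$, and
suppose that $P_j$ is given, with $j<n$. The coefficient of $v^j$ in $P_j$
has absolute value at most
\[
\sum_{0\leq i<B_jL}\binom ij\leq(B_jL)^{j+1}.
\]
So $\alpha-P_j\equiv av^j\pmod{v^{j+1}}$ with $|a|\leq(2B_jL)^{j+1}$.
Apply $(*)$ with $2B_jL$ in place of $L$ to get a polynomial $R$ of degree
less than $2e_jB_jL$. Then
\[
P_{j+1}=P_j+y^{B_jL}R
\]
has the required properties. The claim follows with $P=P_n$ and $C=B_n$.

\item For $\eta\in K(X)$ of rank zero, define
\[
\nu(\eta)=\inf\{\,\|\beta\| : \beta\in v\Lambda,\ \eta-\beta\in\cS\,\}
\in[0,\infty].
\]
It suffices to show that $\nu(\eta y^{-mn})<\epsilon m$ for arbitrarily
large $m$. We use three properties of $\nu$.

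(a) $\nu(\eta+\eta')\leq\nu(\eta)+\nu(\eta')$. This follows from
\eqref{norm}, since $\cS$ is closed under addition.

(b) $\nu(\eta y^{-s})\leq\nu(\eta)+(n+1)s$ for $s\geq 0$. Indeed, suppose
$\eta-\beta\in\cS$. By Lemma~\ref{serre}, $\eta=[G]-n+\beta$ with $G$
globally generated of rank $n$. Then
\[
\eta y^{-s}=\bigl([G(s)]-n\bigr)+\bigl(\beta y^{-s}-n(y^{-s}-1)\bigr).
\]
The first term lies in $\cS$. The second lies in $v\Lambda$, and by
\eqref{norm} its norm is at most $\|\beta\|+(n+1)s$.

(c) $\nu(\eta)<\infty$ for every $\eta$ of rank zero. To see this, write
$\eta=[V]-[V']$ with $V$ and $V'$ vector bundles. Choose a surjection
$\cO(-a)^{\oplus b}\to V'$ and let $V''$ be its kernel. Then
$U=V\oplus V''$ is a vector bundle of rank $b$, and $\eta=[U]-by^a$. Hence
\[
\eta y^{-s}=\bigl([U(s)]-b\bigr)+b(1-y^{a-s}).
\]
As $U(s)$ is globally generated for large $s$, we find that
$\nu(\eta y^{-s})$ is finite for large $s$. The same applies to $-\eta$.
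So by (a) there is an $s_0\geq 1$ such that $\nu(\lambda\eta y^{-s})$ is
finite for all $\lambda\in\Z$ and all $s\geq s_0$. The relation
$(1-y^{-s_0})^{n+1}=0$ expresses $1$ as an integer combination of the
$y^{-is_0}$ with $1\leq i\leq n+1$. Multiplying it by $\eta$ and using
(a), we get (c).

Now fix an integer $M\geq 2(n+1)^3/\epsilon$. Let
$\sum_{i=0}^n\lambda_iZ^i\in\Z[Z]$ be the remainder of $Z^{Mn}$ on
division by $(Z-1)^{n+1}$. Let $s\geq 1$ and $m=Ms$. Since
$(y^{-s}-1)^{n+1}=0$, substituting $Z=y^{-s}$ gives
\[
y^{-mn}=\sum_{i=0}^n\lambda_i\,y^{-is}.
\]
The integers $\lambda_i$ do not depend on $s$. By (a) and (b),
\[
\nu(\eta y^{-mn})\leq\sum_{i=0}^n\nu(\lambda_i\eta)+(n+1)^3s
\leq\sum_{i=0}^n\nu(\lambda_i\eta)+\frac{\epsilon m}{2}.
\]
The sum on the right is independent of $s$, and it is finite by (c). Hence
$\nu(\eta y^{-mn})<\epsilon m$ for all large $s$.

\end{enumerate}

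\section{The complex case}\label{complex}

From now on $k=\C$. A topological complex vector bundle on $X(\C)$ is
called algebraic if it is isomorphic to the bundle underlying an algebraic
one. We use two standard facts about a finite CW complex $Y$.

\begin{enumerate}
\item[(T1)] If $\dim Y\leq 2r$, two complex vector bundles of rank $r$ on
$Y$ with the same class in $K^0_{\rm top}(Y)$ are isomorphic
\cite[Chapter 9, \S1]{Hus}.
\item[(T2)] If $H^*(Y,\Z)$ is torsion free, the Chern character is
injective on $K^0_{\rm top}(Y)$, and the first non-zero component of the
Chern character of any non-zero element is an integral class
\cite[\S2.5]{AH}.
\end{enumerate}

\begin{corollary}\label{top}
Let $X$ be a connected quasi-projective complex variety of dimension
$n\geq1$. A topological vector bundle of rank at least $n$ on $X(\C)$ is
algebraic if and only if its class lies in the image of
$K(X)\to K^0_{\rm top}(X(\C))$.
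\end{corollary}

\begin{proof}
Necessity is clear. Conversely, a preimage of the class is the class of an
algebraic bundle by Theorem~\ref{main}. The space $X(\C)$ has the homotopy
type of a finite complex of dimension at most $2n$, so (T1) applies.
\end{proof}

\begin{corollary}\label{chern}
Let $X$ be a connected smooth projective complex variety of dimension
$n\geq1$ with $H^*(X,\Z)$ torsion free. Suppose that an integral
cohomology class is algebraic whenever a non-zero multiple of it is. Then
a topological vector bundle of rank at least $n$ on $X$ is algebraic if
and only if its Chern classes are algebraic.
\end{corollary}

\begin{proof}
Again necessity is clear. Let $\theta\in K^0_{\rm top}(X(\C))$ be a
non-zero class such that all components of $\ch(\theta)$ are rational
combinations of algebraic cycles. By (T2) and the hypothesis, the first
non-zero component is $\sum n_i[Z_i]$, where the $n_i$ are integers and
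the $Z_i$ are subvarieties of some codimension $c$. As $X$ is smooth, each
$\cO_{Z_i}$ has a class in $K(X)$. Its Chern character is $[Z_i]$ plus
rational algebraic classes of higher codimension. So the Chern character
of $\theta-\sum n_i[\cO_{Z_i}]$ is again rationally algebraic, and it
vanishes in codimension at most $c$. Repeating this and using the
injectivity of $\ch$, we see that $\theta$ comes from $K(X)$. Now apply
Corollary~\ref{top}.
\end{proof}

If a smooth projective variety has a paving by affine spaces, its
cohomology is freely generated by the closures of the cells. So on such a
variety {\em every} topological vector bundle of rank at least the
dimension is algebraic. This covers projective spaces, Grassmannians and
all other flag varieties, and smooth projective toric varieties. In
dimension at least two, Theorem~\ref{main} shows further that each of
these bundles carries an unbounded family of algebraic structures.

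For $\PP^n$ the result says that Schwarzenberger's congruences are
sufficient.

\begin{corollary}
Let $c_1,\dots,c_n$ be integers, and write
\[
1+c_1t+\dots+c_nt^n=\prod_{i=1}^n(1+\delta_it),\qquad\delta_i\in\C .
\]
There is an algebraic vector bundle of rank $n$ on $\PP^n$ with Chern
classes $c_1,\dots,c_n$ if and only if
\[
\sum_{i=1}^n\binom{\delta_i}{j}\in\Z\qquad\text{for } 1\leq j\leq n .
\]
\end{corollary}

\begin{proof}
Let $H$ be the hyperplane class and $u=e^H-1$. The Chern character
identifies $K(\PP^n)$ with $\Z[u]/(u^{n+1})$. A class of rank $n$ has the
given Chern classes exactly when its Chern character is
\[
\sum_{i=1}^n e^{\delta_iH}=\sum_{i=1}^n(1+u)^{\delta_i}
=\sum_{j=0}^n\Bigl(\sum_{i=1}^n\binom{\delta_i}{j}\Bigr)u^j .
\]
So the stated condition holds if and only if such a class exists, and
Theorem~\ref{main} applies.
\end{proof}

For example, $1+cH^n$ is the total Chern class of an algebraic bundle of
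rank $n$ on $\PP^n$ if and only if $(n-1)!$ divides $c$. The element
$r+u^n$ of $K(\PP^n)$ has rank $r$ and $c_n=\pm(n-1)!\neq 0$, so it is not
the class of a vector bundle when $r<n$. Thus the bound on the rank in
Theorem~\ref{main} is sharp.

\begin{thebibliography}{Hor78}

\bibitem[ABH]{ABH}
A.~Asok, T.~Bachmann and M.~J.~Hopkins,
{\em Algebraic vs.\ analytic: a survey}, arXiv:2607.26190.

\bibitem[AFH]{AFH}
A.~Asok, J.~Fasel and M.~J.~Hopkins,
{\em Obstructions to algebraizing topological vector bundles},
Forum Math. Sigma 7 (2019), e6.

\bibitem[AH]{AH}
M.~F.~Atiyah and F.~Hirzebruch,
{\em Vector bundles and homogeneous spaces},
Proc. Sympos. Pure Math. 3, Amer. Math. Soc., 1961, 7--38.

\bibitem[AR]{AR}
M.~F.~Atiyah and E.~Rees,
{\em Vector bundles on projective 3-space},
Invent. Math. 35 (1976), 131--153.

\bibitem[BFL]{BFL}
A.~Boralevi, D.~Faenzi and P.~Lella,
{\em A construction of equivariant bundles on the space of symmetric
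forms}, Rev. Mat. Iberoam. 38 (2022); arXiv:1804.06211.

\bibitem[BP]{BP}
C.~B\u{a}nic\u{a} and M.~Putinar,
{\em On complex vector bundles on projective threefolds},
Invent. Math. 88 (1987), 427--438.

\bibitem[Cas]{Cas}
P.~Cascini,
{\em Weighted Tango bundles on $\PP^n$ and their moduli spaces},
Forum Math. 13 (2001), 251--260.

\bibitem[Hor68]{Hor68}
G.~Horrocks,
{\em A construction for locally free sheaves},
Topology 7 (1968), 117--120.

\bibitem[Hor78]{Hor78}
G.~Horrocks,
{\em Examples of rank three vector bundles on five-dimensional projective
space}, J. London Math. Soc. (2) 18 (1978), 15--27.

\bibitem[Hus]{Hus}
D.~Husemoller, {\em Fibre Bundles}, third edition, Springer, 1994.

\bibitem[OSS]{OSS}
C.~Okonek, M.~Schneider and H.~Spindler,
{\em Vector Bundles on Complex Projective Spaces}, Birkh\"auser, 1980.

\bibitem[Pro]{Pro}
E.~Prouhet,
{\em M\'emoire sur quelques relations entre les puissances des nombres},
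C. R. Acad. Sci. Paris 33 (1851), 225.

\bibitem[Sch]{Sch}
R.~L.~E.~Schwarzenberger,
{\em Vector bundles on algebraic surfaces},
Proc. London Math. Soc. (3) 11 (1961), 601--622.

\bibitem[Ser]{Ser}
J.-P.~Serre,
{\em Modules projectifs et espaces fibr\'es \`a fibre vectorielle},
S\'eminaire Dubreil--Pisot 1957/58, expos\'e 23.

\bibitem[Tan]{Tan}
H.~Tango,
{\em An example of indecomposable vector bundle of rank $n-1$ on $\PP^n$},
J. Math. Kyoto Univ. 16 (1976), 137--141.

\bibitem[Tho]{Tho}
A.~Thomas,
{\em Almost complex structures on complex projective spaces},
Trans. Amer. Math. Soc. 193 (1974), 123--132.

\bibitem[Vog]{Vog}
J.~A.~Vogelaar,
{\em Constructing vector bundles from codimension-two subvarieties},
thesis, Leiden, 1978.

\bibitem[Wes]{Wes}
R.~Westwick,
{\em Examples of constant rank spaces},
Linear and Multilinear Algebra 28 (1990), 155--174.

\end{thebibliography}

\end{document}
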